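\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Aut}{Aut}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}

\begin{document}
\title{Bounded multiplicities on $\GL_2$ in depth aspect}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a number field with a complex place and let $\p$ be a prime with $F_\p=\Q_p$. We show that the number of cohomological cuspidal representations of $\GL_2$ over $F$ with fixed weight, fixed level away from $\p$ and prescribed inertial class at $\p$ is bounded independently of that class. In particular the Bianchi newforms of level $\p^k$ with a given primitive nebentypus span a space of bounded dimension as $k\to\infty$, the trivial bound being $p^k$. A similar statement holds for the multiplicity of a Hecke eigenvalue of classical modular forms.
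\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Multiplicity problem}
The space of classical newforms of fixed weight $w\geq 2$, level $p^k$ and a given primitive nebentypus of the right parity has dimension of order $p^k$. When the archimedean component is tempered but not square-integrable there is no dimension formula, and the trace formula saves only logarithms over the trivial bound. Finding the true size of such spaces is an old problem. Power savings were obtained by Duke \cite{Du} for weight one forms, by Calegari and Emerton \cite{CE} for cohomological forms in principal congruence towers, and by Marshall \cite{Ma}, Yongquan Hu \cite{Hu1} and Fu \cite{Fu} for cohomological forms in the weight aspect. We consider cohomological forms with a fixed nebentypus, or more generally a fixed inertial class, at a prime of degree one.

Let $F$ be a number field, $\p$ a prime with $F_\p=\Q_p$, and $\n$ an ideal prime to $\p$. Let $V$ be an irreducible complex algebraic representation of $\mathrm{Res}_{F/\Q}\GL_2$. Denote by $\cA(V,\n)$ the set of cuspidal representations of $\GL_2(\A_F)$ which are cohomological of weight $V$ (Definition \ref{Defn:coh}) and whose conductor away from $\p$ divides $\n$. The ramification at $\p$ and the central character are allowed to vary, and $p=2$ is allowed.

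\begin{theo}\label{Theo:main}
Suppose that $F$ is not totally real. There is a constant $C=C(F,\p,\n,V)$ such that for every inertial class $\mathfrak{s}$ of irreducible representations of $\GL_2(F_\p)$,
\begin{equation}
\#\{\pi\in\cA(V,\n):\pi_\p\in\mathfrak{s}\}\leq C.
\end{equation}
\end{theo}

\begin{cor}\label{Cor:main}
Suppose that $F$ is not totally real.
\begin{enumerate}
\item Let $\chi$ be a character of $\Z_p^\times$ of conductor $p^k$, $k\geq1$. At most $C$ members of $\cA(V,\n)$ have conductor exponent $k$ at $\p$ and central character restricting to $\chi$.
\item Let $\Q(\pi)$ be the field of rationality of $\pi\in\cA(V,\n)$. The degree of $\Q(\pi)(\mu_{p^\infty})$ over $\Q(\mu_{p^\infty})$ is bounded independently of $\pi$.
\end{enumerate}
\end{cor}

Now let $F$ be imaginary quadratic, let $\Gamma\subset\SL_2(O_F)$ be a congruence subgroup of level prime to $\p$, and put $b_k=\dim H^1_{\mathrm{cusp}}(\Gamma(\p^k),V)$. Calegari and Emerton proved that $b_k\ll p^{2k}$, observed that a single newform gives $b_k\gg p^k$, and asked how tight their bound is \cite[Section 3]{CE}. We show that there is no intermediate rate of growth.

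\begin{theo}\label{Theo:gap}
Exactly one of the following holds.
\begin{enumerate}
\item $b_k=0$ for all $k$.
\item $b_k\asymp p^k$ for all large $k$.
\item $b_k\asymp p^{2k}$ along an infinite sequence of $k$.
\end{enumerate}
In particular $b_k=o(p^{2k})$ implies $b_k=O(p^k)$.
\end{theo}

Over $\Q$, prescribing one Hecke eigenvalue has the same effect as the presence of a complex place.

\begin{theo}\label{Theo:Hecke}
Fix $w\geq2$, distinct primes $p,\ell$, an integer $N\geq 1$ prime to $p\ell$, and $\lambda\in\C$.
\begin{enumerate}
\item Consider the newforms $f$ of weight $w$, level dividing $Np^\infty$ and any nebentypus, with $|a_\ell(f)|=|\lambda|$. The number of these with a given inertial class at $p$ is bounded independently of the class.
\item The multiplicity of $\lambda$ as an eigenvalue of $T_\ell$ on $S_w(\Gamma_0(Np^n))$ is $O(p^{n/2})$.
\end{enumerate}
\end{theo}

Both bounds are attained by CM forms (Remark \ref{Rem:CM}).

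\subsection{Minimal vector}
Suppose that $\pi_\p$ first has fixed vectors under the principal congruence subgroup of level $p^k$ in $\SL_2(\Z_p)$. We detect $\pi$ by an eigenvector for a neighbourhood of radius about $p^{-k/2}$ of a compact torus. Such vectors were introduced into the analytic theory under the name of minimal vectors by Yueke Hu, Nelson and Saha \cite{HNS}, and were extended to $\GL_n$ and to induced representations in \cite{Hu2}. We construct a version for $\SL_2$ which exists in every representation of large level and has two properties.
\begin{enumerate}
\item[(I)] Its eigenvalue on a generator of the torus is a root of unity of order about $p^k$. So it has about $p^k$ linearly independent Galois conjugates.
\item[(II)] The span of these conjugates has about $p^k$ linearly independent translates under $\SL_2(\Z_p)$.
\end{enumerate}
Betti cohomology is defined over a fixed number field. Hence each form in a given inertial class forces about $p^{2k}$ dimensions of cohomology at level $\p^k$, while the whole cohomology has dimension $O(p^{2k})$.

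\subsection{Comparison}
The global bound $O(p^{2k})$ is that of \cite{CE} and rests on a theorem of Harris \cite{Ha}. Dividing it by the dimension of the local fixed vectors shows that there are $O(p^k)$ forms at level $k$ up to twist. This is the assertion of Theorem \ref{Theo:main} on average over the inertial classes, but for a single class it is only the trivial bound. The contribution of this paper is the passage from the average to every class.

The mod $p$ estimates of \cite{Ma} and \cite{Hu1} concern a congruence subgroup of index $M$ which is essentially conjugate to $\Gamma_0(p^k)$. For cotorsion coefficients they give $M^{2/3}$ and $M^{1/2}\log M$ respectively. So they save at most a square root, whereas Corollary \ref{Cor:main} saves the whole index. In the weight aspect the sharp bound for Bianchi forms is due to Fu \cite{Fu}. For Theorem \ref{Theo:Hecke}(2), the best earlier bound we know is $O(p^n/n)$, from Murty and Sinha's effective version \cite{MS} of Serre's equidistribution theorem \cite{Se}.

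The use of Galois conjugation to pass from an average over characters to a single character is familiar from abelian Iwasawa theory and from Rohrlich's work \cite{Ro}. It is also well known that deep ramification forces large cyclotomic fields into the Hecke field; see \cite{Br}.

\subsection{Further questions}
We do not prove that $\cA(V,\n)$ is finite up to twist, and we do not exclude case (3) of Theorem \ref{Theo:gap}. Our argument applies equally to Theorem \ref{Theo:Hecke}, where finiteness can fail, so this would need a further idea. Corollary \ref{Cor:main}(2) relates the question to the growth of Hecke fields over $\Q(\mu_{p^\infty})$, which Hida studied for ordinary elliptic forms in \cite{Hi}.

The hypothesis $F_\p=\Q_p$ is essential to the method. For larger local fields or groups of higher rank, the inertial classes up to twist depend on several $p$-adic parameters, and one Galois orbit is no longer a positive proportion of them.

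\section{Preliminary notations and results}

Let $G=\SL_2(\Z_p)$ and let $G_k$ be the kernel of reduction modulo $p^k$, so that $[G:G_k]\asymp p^{3k}$. Let $v_p$ be the valuation on $\Q_p$ and $\psi$ an additive character of $\Q_p$ with kernel $\Z_p$. For $\beta\in M_2(\Z_p)$ put $\disc\beta=(\Tr\beta)^2-4\det\beta$. Implied constants may depend on $F,\p,\n,V,\ell,\lambda$, but never on $k$ or on the inertial class.

Two irreducible representations of $\GL_2(\Q_p)$ lie in the same inertial class if their supercuspidal supports agree up to unramified twists. Write $\A=\A_F$ and $\mathfrak{g}=\mathfrak{sl}_2(F_\infty)$. Let $K_\infty$ be the standard maximal compact subgroup of $\SL_2(F_\infty)$, and $Z_\infty^\circ$ the identity component of the centre of $\GL_2(F_\infty)$.

\begin{defn}\label{Defn:coh}
A cuspidal representation $\pi$ of $\GL_2(\A)$ is \emph{cohomological of weight $V$} if $Z_\infty^\circ$ acts trivially on $\pi_\infty\otimes V$ and $H^*(\mathfrak{g},K_\infty;\pi_\infty\otimes V)\neq0$.
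\end{defn}

Fix a number field $E\subset\C$ containing the Galois closure of $F$, and a model $V_E$ of $V$ over $E$. For a compact open subgroup $U$ of $\SL_2(\A^{\p,\infty})$ put
\begin{equation}\label{Eq:Gamma}
\Gamma=\SL_2(F)\cap UG,\qquad \Gamma(\p^k)=\SL_2(F)\cap UG_k .
\end{equation}
By strong approximation $\Gamma/\Gamma(\p^k)=G/G_k$. Thus
\begin{equation}\label{Eq:Shapiro}
H^i(\Gamma(\p^k),V_E)=H^i(\Gamma,V_E\otimes E[G/G_k])
\end{equation}
is a representation of $G/G_k$ over $E$.

\begin{lem}[Harris]\label{Lem:Harris}
Let $A$ be a matrix over the group ring $E[G]$. There is a constant $\rho$ such that the linear map which $A$ induces between powers of $E[G/G_k]$ has rank $\rho\,[G:G_k]+O(p^{2k})$.
\end{lem}
\begin{proof}
Embed $E$ in a finite extension $L$ of $\Q_p$. Harris's theorem (\cite{Ha}, see also \cite[Section 2]{CE}) says that if $M$ is a finitely generated module of rank $r$ over $L\otimes\Z_p[[G_2]]$, then $\dim_L M_{G_k}=r\,[G_2:G_k]+O(p^{2k})$. Apply it to the cokernel of $A$ over $L\otimes\Z_p[[G]]$.
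\end{proof}

The next lemma is the bound of \cite{CE}. We include the short argument because we also need a variant.

\begin{lem}\label{Lem:CE}
If $F$ is not totally real, then $\dim H^i(\Gamma(\p^k),V_E)\ll p^{2k}$ for every $i$.
\end{lem}
\begin{proof}
As $\Gamma$ is arithmetic, $\Z$ has a resolution by finitely generated free $\Z[\Gamma]$-modules. Choose a basis of $V_E$. Then \eqref{Eq:Shapiro} is computed by a complex whose differentials are matrices over $E[G]$ independent of $k$. By Lemma \ref{Lem:Harris} its dimension is $\rho_i[G:G_k]+O(p^{2k})$.

Since $\SL_2(F_\infty)$ has no discrete series, the cuspidal cohomology has dimension $o(p^{3k})$ by \cite{Sa}. The quotient by the cuspidal cohomology has dimension $o(p^{3k})$ by \cite{RS}. Hence $\rho_i=0$.
\end{proof}

For the variant let $F=\Q$, let $V$ restrict to $\mathrm{Sym}^{w-2}$ on $\SL_2$, and let $U=U^\ell\,\SL_2(\Z_\ell)$. Let $\mathcal{T}$ be the Hecke operator of the double coset $\SL_2(\Z_\ell)\,\mathrm{diag}(\ell,\ell^{-1})\,\SL_2(\Z_\ell)$.

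\begin{lem}\label{Lem:CEHecke}
Suppose that $\Gamma$ is torsion-free. For $\alpha\in E$, the kernel of $\mathcal{T}-\alpha$ on $H^1(\Gamma(p^k),V_E)$ is a representation of $G/G_k$ of dimension $O(p^{2k})$.
\end{lem}
\begin{proof}
The operator $\mathcal{T}$ commutes with $G$. Let $\Delta=\SL_2(\Q)\cap U^\ell\,\SL_2(\Q_\ell)\,G$. This is a subgroup of $G$, so $Y=V_E\otimes E[G/G_k]$ is a $\Delta$-module. Under \eqref{Eq:Shapiro}, $\mathcal{T}$ becomes the operator of a double coset $\Gamma\delta\Gamma=\bigsqcup_i\delta_i\Gamma$ in $\Delta$. On cocycles it is given by
\[
(\mathcal{T}c)(\gamma)=\sum_i\delta_i\,c(\delta_i^{-1}\gamma\delta_{i'}),
\]
where $i'$ is determined by $\delta_i^{-1}\gamma\delta_{i'}\in\Gamma$.

The group $\Gamma$ is free, say of rank $r$, and evaluation on generators identifies the cocycles with $Y^r$. Both $\mathcal{T}:Y^r\to Y^r$ and the coboundary $d:Y\to Y^r$ are then given by matrices over $\Z[\Delta]$ independent of $k$. The kernel and cokernel of $\mathcal{T}-\alpha$ on $H^1$ have the same dimension, which by Lemma \ref{Lem:Harris} is
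\[
\dim Y^r/\bigl(dY+(\mathcal{T}-\alpha)Y^r\bigr)=\rho\,[G:G_k]+O(p^{2k}).
\]

It remains to see that $\rho=0$. By Eichler--Shimura, $H^1$ consists of two copies of $S_w(\Gamma(p^k))$ and an Eisenstein part of dimension $O(p^{2k})$. The eigenvalue $\alpha$ determines a single spherical representation of $\SL_2(\Q_\ell)$, which has Plancherel measure zero. By the limit multiplicity theorem for principal congruence subgroups of $\SL_2$ at the places $\{\infty,\ell\}$ (\cite{FLM}; compare \cite{Se}), the corresponding space of cusp forms has dimension $o(p^{3k})$.
\end{proof}

\section{Minimal vector}
In this section implied constants depend only on $p$.

\subsection{Construction}
Let $k\geq12$, and put $j=\lceil k/2\rceil$ and $m=k-j\geq6$. Since $2j\geq k$, the map $g\mapsto p^{-j}(g-1)$ identifies $G_j/G_k$ with the additive group of trace zero matrices in $M_2(\Z/p^m)$. So every character of $G_j/G_k$ has the form
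\begin{equation}
\chi_\beta(g)=\psi\bigl(p^{-k}\Tr(\beta(g-1))\bigr),\qquad\beta\in M_2(\Z_p).
\end{equation}
We have $\chi_\beta=\chi_{\beta'}$ if and only if $\beta-\beta'$ is scalar modulo $p^m$. In any representation of $G$, an element $g$ maps the $\chi_\beta$-eigenspace to the $\chi_{g\beta g^{-1}}$-eigenspace. Define
\begin{equation}
H_\beta=2\beta-\Tr\beta,\qquad t_\beta=\exp(p^2H_\beta)\in G_2 .
\end{equation}
Then $t_\beta$ commutes with $\beta$, and $\Tr(\beta H_\beta)=\disc\beta$.

\begin{defn}
A \emph{minimal type of level $k$} is a pair $\theta=(\beta,\zeta)$ such that
\begin{enumerate}
\item $\beta\in M_2(\Z_p)$ is not scalar modulo $p$, and $v_p(\disc\beta)\leq4$;
\item $\zeta$ is a $p$-power root of unity of order at least $p^{k-6}$.
\end{enumerate}
For a complex representation $W$ of $G$, let $W^\theta$ be the subspace on which $G_j$ acts by $\chi_\beta$ and $t_\beta$ acts by $\zeta$. Its nonzero elements are the \emph{minimal vectors} of type $\theta$. They are fixed by $G_k$.
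\end{defn}

\begin{defn}
The \emph{level} of a nonzero smooth representation $\Pi$ of $\SL_2(\Q_p)$ is the least $k\geq0$ with $\Pi^{G_k}\neq0$. The level of a representation of $\GL_2(\Q_p)$ is the level of its restriction.
\end{defn}

\begin{lem}\label{Lem:existence}
A smooth representation $\Pi$ of $\SL_2(\Q_p)$ of level $k\geq12$ contains a minimal vector whose type has level $k$.
\end{lem}
\begin{proof}
The first step is the usual argument for fundamental strata; see \cite{MP}. The abelian group $G_j/G_k$ has an eigenvector $\varphi\in\Pi^{G_k}$, with character $\chi_\beta$ say. If $\beta$ were scalar modulo $p$, then $\chi_\beta$ would be trivial on $G_{k-1}$, contrary to the definition of $k$.

Suppose that $\disc\beta\in4p^3\Z_p$. Then $\Tr\beta\in2\Z_p$, so after subtracting a scalar we may assume $\Tr\beta=0$. Since $\beta$ is not scalar modulo $p$, there is $x\in\Z_p^2$ such that $\beta x,x$ is a basis. Choose a unit $u$ so that the basis $u^{-1}\beta x,\,x$ has determinant $1$. After translating $\varphi$ by an element of $G$ we have
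\[
\beta=\begin{pmatrix}0&u\\ b&0\end{pmatrix},\qquad
\chi_\beta(g)=\psi\bigl(p^{-k}(ug_{21}+bg_{12})\bigr),
\]
and $p^3\mid b$ because $\disc\beta=4ub$. Let $h=\mathrm{diag}(p,p^{-1})$. An element $g\in h^{-1}G_{k-1}h$ has $g_{12}\in p^{k-3}\Z_p$ and $g_{21}\in p^{k+1}\Z_p$, and it lies in $G_j$ since $k-3\geq j$. Hence $\chi_\beta(g)=1$. So $h\varphi$ is fixed by $G_{k-1}$, which is again a contradiction. Therefore $d=v_p(\disc\beta)\leq4$.

The element $t_\beta$ preserves the $\chi_\beta$-eigenspace and acts on it with $p$-power order. We may therefore take $\varphi$ to be an eigenvector of $t_\beta$, with eigenvalue $\zeta$ say. Now
\[
t_\beta^{p^{j-1}}=\exp(p^{j+1}H_\beta)\equiv1+p^{j+1}H_\beta\pmod{p^k}
\]
lies in $G_j$, so
\begin{equation}
\zeta^{p^{j-1}}=\psi(p^{j+1-k}\disc\beta).
\end{equation}
The right side has order $p^{m-1-d}>1$. Thus $\zeta$ has order $p^{k-2-d}\geq p^{k-6}$.
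\end{proof}

\subsection{Translates and Galois conjugates}
Fix a minimal type $\theta=(\beta,\zeta)$ of level $k$. Let
\[
X=\{\chi_{a\beta}:a\in\Z_p^\times\}.
\]
This is the set of generators of the cyclic group generated by $\chi_\beta$. So any two $G$-conjugates of $X$ are equal or disjoint.

\begin{lem}\label{Lem:orbit}
The set $X$ has $\gg p^k$ distinct $G$-conjugates.
\end{lem}
\begin{proof}
The stabiliser $S$ of $X$ contains $G_m$, and consists of the $g$ such that
\begin{equation}\label{Eq:stab}
g\beta g^{-1}\equiv a\beta+b\pmod{p^m}
\end{equation}
for some scalars $a,b$. Comparing discriminants gives $a^2\equiv1\pmod{p^{m-4}}$, which leaves at most $4p^4$ values of $a$ modulo $p^m$. Comparing traces leaves at most two values of $b$ for each $a$.

For fixed $a,b$, the solutions of \eqref{Eq:stab} in $\SL_2(\Z/p^m)$, if there are any, form one coset of the centraliser of $\beta$. As $\beta$ has a cyclic vector, this centraliser is the kernel of the determinant on $R^\times$, where $R=(\Z/p^m)[\beta]$ has $p^{2m}$ elements. The image of the determinant contains the squares in $(\Z/p^m)^\times$, of which there are at least $p^m/8$. So the kernel has at most $8p^m$ elements. We get $[S:G_m]\ll p^m$ and $[G:S]\gg p^{2m}\geq p^{k-1}$.
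\end{proof}

\begin{cor}\label{Cor:dim}
If $\Pi$ has level $k$, then $\dim\Pi^{G_k}\gg p^k$.
\end{cor}
\begin{proof}
For $k\geq12$, Lemmas \ref{Lem:existence} and \ref{Lem:orbit} give $\gg p^k$ distinct characters of $G_j$ in $\Pi^{G_k}$. For $k<12$ there is nothing to prove.
\end{proof}

Over a number field one gains a second factor $p^k$.

\begin{lem}\label{Lem:key}
Let $W$ be a finite-dimensional representation of $G/G_k$ over a number field $E\subset\C$, and put $W_\C=W\otimes_E\C$. Then
\begin{equation}
\dim W_\C^\theta\ll[E:\Q]\,p^{-2k}\dim_E W.
\end{equation}
\end{lem}
\begin{proof}
Let $W_X\subset W_\C$ be the sum of the eigenspaces of $G_j$ for the characters in $X$. The group $\Aut(\C/E)$ acts semilinearly on $W_\C$ and commutes with $G$. Suppose that $\tau\in\Aut(\C/E)$ acts on $\mu_{p^\infty}$ as the $a$-th power, $a\in\Z_p^\times$. Then $\tau(W_\C^\theta)$ has the same dimension as $W_\C^\theta$. On it $G_j$ acts by $\chi_{a\beta}$ and $t_\beta$ acts by $\tau(\zeta)$.

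All these spaces lie in $W_X$. Those belonging to different values of $\tau(\zeta)$ are linearly independent, as they lie in different eigenspaces of $t_\beta$. Since $\zeta$ has at least $p^{k-7}/[E:\Q]$ conjugates over $E$,
\begin{equation}\label{Eq:Galois}
\dim W_X\geq\frac{p^{k-7}}{[E:\Q]}\dim W_\C^\theta.
\end{equation}
Translates of $W_X$ which belong to distinct conjugates of $X$ involve disjoint sets of characters of $G_j$, so they are linearly independent too. By Lemma \ref{Lem:orbit}, $\dim W_\C\gg p^k\dim W_X$. Combine this with \eqref{Eq:Galois}.
\end{proof}

\section{Proof of the main results}

\subsection{From cusp forms to cohomology}
We treat two families at the same time.
\begin{enumerate}
\item[(A)] $F$ is not totally real and $\cA=\cA(V,\n)$.
\item[(B)] $F=\Q$, $V=\mathrm{Sym}^{w-2}$, and $\cA\subset\cA(V,N)$ consists of the representations attached to the newforms with $|a_\ell(f)|=|\lambda|$.
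\end{enumerate}
In case (B), $\mathcal{T}$ acts on the spherical vector of $\pi_\ell$ by
\[
\alpha=\ell^{2-w}|\lambda|^2-\ell-1.
\]
We may assume that $\cA$ is not empty. Then $\alpha$ is algebraic, and we enlarge $E$ to contain it.

For a character $\omega$ of $\Z_p^\times$, let $\cA_\omega$ be the set of $\pi\in\cA$ whose central character at $\p$ restricts to $\omega$.

\begin{lem}\label{Lem:embedding}
There are representations $W_k$ of $G/G_k$ over $E$, with $\dim W_k\ll p^{2k}$, such that for every $\omega$ there is a $G$-equivariant embedding
\begin{equation}
\bigoplus_{\pi\in\cA_\omega}\pi_\p^{G_k}\hookrightarrow W_k\otimes_E\C.
\end{equation}
\end{lem}
\begin{proof}
Let $K\subset\GL_2(\A^{\p,\infty})$ be the principal congruence subgroup of level $\n$. In case (B), take for $\n$ a multiple of $N$ which is at least $3$ and prime to $p\ell$. The group
\[
\A^\times\big/F^\times\det(Z_\infty^\circ)\det(K)\,(\Z_p^\times)^2
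\]
is finite. Choose $g_1,\dots,g_s\in\GL_2(\A)$ whose determinants represent it, with trivial components at infinity, at $\p$ and, in case (B), at $\ell$. Then
\begin{equation}\label{Eq:decomp}
\GL_2(\A)=\bigcup_{i=1}^s\GL_2(F)\,Z_\infty^\circ\,\Z_p^\times\,\SL_2(\A)\,g_iK,
\end{equation}
where $\Z_p^\times$ is embedded in the centre at $\p$. Define $\Gamma_i$ by \eqref{Eq:Gamma} with $U=g_iKg_i^{-1}\cap\SL_2(\A^{\p,\infty})$. None of these choices depends on $k$ or $\omega$. In case (B) each $\Gamma_i$ is torsion-free.

In case (A) put $W_k=\bigoplus_iH^*(\Gamma_i(\p^k),V_E)$. In case (B) let $W_k$ be the kernel of $\mathcal{T}-\alpha$ on $\bigoplus_iH^1(\Gamma_i(p^k),V_E)$. Then $\dim W_k\ll p^{2k}$ by Lemmas \ref{Lem:CE} and \ref{Lem:CEHecke}.

Consider the space of cusp forms
\[
\mathcal{S}=\bigoplus_{\pi\in\cA_\omega}\pi^{KG_k}.
\]
All its elements transform under $Z_\infty^\circ\Z_p^\times$ by the same character, which is determined by $V$ and $\omega$. By \eqref{Eq:decomp}, an element $\phi\in\mathcal{S}$ is determined by the functions $x\mapsto\phi(xg_i)$ on $\SL_2(\A)$. By strong approximation these are cusp forms on $\Gamma_i(\p^k)\backslash\SL_2(F_\infty)$. We obtain an injection of $\mathcal{S}$ into the sum of these spaces of cusp forms. It commutes with $(\mathfrak{g},K_\infty)$, with $G$ and, in case (B), with $\mathcal{T}$.

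Cusp forms are semisimple as $(\mathfrak{g},K_\infty)$-modules, so the map remains injective after applying $H^*(\mathfrak{g},K_\infty;-\otimes V)$. By Borel's theorem \cite{Bo}, the relative Lie algebra cohomology of the cusp forms injects into $H^*(\Gamma_i(\p^k),V)$, compatibly with $G$ and $\mathcal{T}$. Hence
\[
\bigoplus_{\pi\in\cA_\omega}H^*(\mathfrak{g},K_\infty;\pi_\infty\otimes V)\otimes(\pi^{\p,\infty})^K\otimes\pi_\p^{G_k}
\]
embeds in $W_k\otimes_E\C$. In case (B) we use here that this cohomology lies in degree one and that $\mathcal{T}$ acts on it by $\alpha$. The first two factors of each summand are nonzero, and the lemma follows.
\end{proof}

\begin{cor}\label{Cor:count}
There is a constant $C$ such that, for every $\omega$ and every minimal type $\theta$, each of the sets
\[
\cA_\omega^\theta=\{\pi\in\cA_\omega:\pi_\p^\theta\neq0\},\qquad
\cA_\omega^0=\{\pi\in\cA_\omega:\pi_\p^{G_{11}}\neq0\}
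\]
has at most $C$ elements. These sets cover $\cA$.
\end{cor}
\begin{proof}
If $\theta$ has level $k$, then Lemmas \ref{Lem:embedding} and \ref{Lem:key} give
\[
\#\cA_\omega^\theta\leq\dim(W_k\otimes_E\C)^\theta\ll p^{-2k}\dim W_k\ll1.
\]
Also $\#\cA_\omega^0\leq\dim W_{11}$. The last assertion follows from Lemma \ref{Lem:existence}.
\end{proof}

\subsection{Proof of Theorems \ref{Theo:main} and \ref{Theo:Hecke}(1)}
Let $\mathfrak{s}$ be an inertial class. It determines the restriction $\omega$ of the central character to $\Z_p^\times$.

Suppose first that $\mathfrak{s}$ is the class of a pair of characters which agree on $\Z_p^\times$. Its members are twists of representations with an Iwahori-fixed vector, so they have level at most $1$.

Otherwise the members of $\mathfrak{s}$ are either the unramified twists of one supercuspidal representation, or irreducible principal series whose inducing characters are fixed on $\Z_p^\times$. In both cases they all have the same restriction to $G$. By Lemma \ref{Lem:existence}, either they all have level at most $11$, or they all contain a minimal vector of the same type $\theta$.

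Thus $\{\pi\in\cA:\pi_\p\in\mathfrak{s}\}$ always lies in one of the sets of Corollary \ref{Cor:count}. \qed

\subsection{Proof of Corollary \ref{Cor:main}}
Suppose that a generic representation of $\GL_2(\Q_p)$ and its central character have the same conductor $p^k$, $k\geq1$. Then it is a principal series with one unramified inducing character. So $\chi$ determines its inertial class, and (1) follows from Theorem \ref{Theo:main}.

For (2) we use \cite[Th\'eor\`eme 3.13]{Cl}. It says that $\Q(\pi)$ is a number field, and that for $\tau\in\Aut(\C/E)$ the conjugate $\pi_f^\tau$ of the finite part of $\pi$ is the finite part of a cuspidal representation $\pi^\tau$, cohomological of the same weight. Conjugation preserves conductors, so $\pi^\tau\in\cA(V,\n)$.

Let $E'=E(\mu_{p-1},\mu_{p^\infty})$. An automorphism fixing $E'$ fixes the values of every $\omega$, $\chi_\beta$ and $\zeta$. It therefore preserves each set in Corollary \ref{Cor:count}. Hence $\pi$ has at most $C$ conjugates over $E'$, and
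\[
[\Q(\pi)(\mu_{p^\infty}):\Q(\mu_{p^\infty})]\leq C(p-1)[E:\Q].
\]
This proves (2). \qed

\subsection{Proof of Theorem \ref{Theo:gap}}
The union $\mathcal{H}$ of the spaces $H^1_{\mathrm{cusp}}(\Gamma(\p^k),V)$ is an admissible semisimple representation of $\SL_2(\Q_p)$ with $\dim\mathcal{H}^{G_k}=b_k$. Its irreducible summands are infinite-dimensional, because a cusp form fixed by $\SL_2(F_\p)$ vanishes by strong approximation. If $\mathcal{H}=0$ we are in case (1).

Suppose that $\mathcal{H}\neq0$ and that the levels of its summands are bounded. By admissibility there are finitely many summands. Each summand $\Pi$ satisfies $\dim\Pi^{G_k}\asymp_\Pi p^k$ for large $k$, by the Harish-Chandra--Howe character expansion. This is case (2).

Otherwise there are infinitely many $k\geq12$ for which $\mathcal{H}$ has a summand of level exactly $k$. For such $k$, the space $\mathcal{H}^{G_k}$ contains a minimal vector whose type has level $k$, by Lemma \ref{Lem:existence}. For imaginary quadratic $F$, the space $H^1_{\mathrm{cusp}}$ is the kernel of restriction to the Borel--Serre boundary \cite{Hr}, so $\mathcal{H}^{G_k}$ is defined over $E$. Lemma \ref{Lem:key} gives $b_k\gg p^{2k}$, and Lemma \ref{Lem:CE} gives the opposite inequality. This is case (3). \qed

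\subsection{Proof of Theorem \ref{Theo:Hecke}(2)}
Take case (B) with $\omega=1$. By Lemma \ref{Lem:embedding} and Corollary \ref{Cor:dim}, there are $O(p^k)$ representations $\pi\in\cA_1$ for which $\pi_p$ has level exactly $k$.

Let $p^c$ be the conductor of such a $\pi_p$. A diagonal translate of the newvector is fixed by $G_{\lceil c/2\rceil}$, so $c\geq2k-1$. The contribution of $\pi$ to $S_w(\Gamma_0(Np^n))$ is zero if $c>n$, and otherwise has dimension $O_N(n-c+1)$. The multiplicity of $\lambda$ is therefore
\[
\ll\sum_{0\leq k\leq(n+1)/2}p^k(n-2k+2)\ll p^{n/2},
\]
as claimed. \qed

\begin{rem}\label{Rem:CM}
Let $w$ be even, and let $L$ be an imaginary quadratic field in which $\ell$ is inert and $p$ is unramified. Fix a Hecke character $\xi$ of $L$ whose theta series has weight $w$, trivial nebentypus and level $N$ prime to $p\ell$. Twist $\xi$ by the ring class characters of conductor dividing $p^{\lfloor n/2\rfloor}$. This gives $\gg p^{n/2}$ newforms in $S_w(\Gamma_0(Np^n))$, all with $a_\ell=0$. So the exponent in Theorem \ref{Theo:Hecke}(2) cannot be lowered in general, and infinitely many inertial classes can occur in Theorem \ref{Theo:Hecke}(1).
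\end{rem}

\end{document}
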